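\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}

\title{Logarithmic Bounds for Generic Polynomial Progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every subset of $[N]$ of density $(\log N)^{-c}$ contains a nontrivial progression $x,x+P_1(y),\dots,x+P_k(y)$, provided that the pairwise differences of $0,P_1,\dots,P_k$ have a common degree and vanish to a common positive order at the origin. This covers generic polynomial progressions of every length and degree. We obtain a bound of the same shape for similar copies of any finite configuration in $\Z^r$.

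The proof lifts the problem to a box with an anisotropic dilation symmetry and passes to a single extremal subgrid. Its main input is an inverse theorem for the Gowers norms with polynomial correlation, phrased in terms of decision trees, which we derive using Leng's efficient equidistribution theory for nilsequences.
\end{abstract}

\maketitle

\section{Introduction}
In 1996, Bergelson and Leibman \cite{BL} extended Szemer\'edi's theorem to polynomial progressions.

\begin{theorem}\label{t:BL}
Let $P_1,\dots,P_k\in\Z[y]$ vanish at $0$. If $A\subseteq[N]$ contains no progression
\begin{equation}\label{e:prog}
x,\ x+P_1(y),\ \dots,\ x+P_k(y)\qquad(y\ne0),
\end{equation}
then $|A|=o(N)$.
\end{theorem}

Their proof is ergodic and gives no rate. Since the work of Gowers \cite{Gow} on arithmetic progressions, it has been a central problem of higher order Fourier analysis to find reasonable bounds in Theorem~\ref{t:BL} and in its multidimensional versions.

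Leng \cite{Len} proved an equidistribution theorem for nilsequences whose losses are single exponential in the dimension, and named this problem among its intended applications. His theorem underlies the quasi-polynomial inverse theorem of Leng, Sah and Sawhney \cite{LSSa}. For arithmetic progressions these tools gave the density bound $\exp(-(\log\log N)^c)$ in \cite{LSSb}, and then $\exp(-(\log N)^c)$ in a recent preprint of OpenAI \cite{OAI}. Much less is known for polynomial progressions.

\subsection{Passing to subprogressions and previous work}
Prendiville \cite{Pre17} obtained the bound $(\log\log N)^{-c}$ when $P_i(y)=c_iy^d$. Peluse \cite{Pel}, building on work with Prendiville \cite{PP}, obtained the same bound for polynomials of distinct degrees, and Shao and Wang \cite{SW} improved this to $(\log N)^{-c}$. Altman and Sawhney \cite{AS} treated $P_i=iP$ for arbitrary $P$, with the bound $(\log\log\log N)^{-c}$. See \cite{PSS,BGS} for further cases. In higher dimensions, Prendiville \cite{Pre15} proved a doubly logarithmic bound for four-term matrix progressions such as tilted squares.

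Two obstacles stand in the way of a more general logarithmic bound. The first is structural. A density increment argument passes to a progression on which some nilsequence is nearly constant. The common difference $q$ of this progression is far larger than its length, and $P_i(y)$ becomes $P_i(qy)/q$, which in general no longer fits inside it. Transference arguments avoid this by comparing \eqref{e:prog} with a linear pattern. But long polynomial progressions typically satisfy identities mixing different degrees, of the same kind as
\[x^2-2(x+y)^2+(x+2y)^2=2(x+y^2)-2x,\]
and their linearizations do not (see \cite{Kuc}).

The second obstacle is quantitative. A set of density $\alpha$ may undergo $\log(1/\alpha)$ doublings of density. To reach $\alpha=(\log N)^{-c}$, the average doubling can cost only a constant factor in $\log N$, however small $\alpha$ is.

\subsection{Statement of the main theorem}
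\begin{definition}
Distinct polynomials $P_0=0,P_1,\dots,P_k\in\Z[y]$ vanishing at $0$ are \emph{balanced} if the differences $P_i-P_{i'}$, $i\ne i'$, all have the same degree and all have the same order of vanishing at $0$.
\end{definition}

Polynomials of degree at most $d$ are balanced as soon as their coefficients of $y$ are distinct and their coefficients of $y^d$ are distinct. A generic progression of any length and degree is therefore balanced. So is $x,x+P(y),\dots,x+kP(y)$ for every nonzero $P$ with $P(0)=0$.

\begin{theorem}\label{t:main}
Let $0,P_1,\dots,P_k$ be balanced. There is $c>0$ such that every $A\subseteq[N]$ containing no progression \eqref{e:prog} satisfies $|A|\ll N(\log N)^{-c}$.
\end{theorem}

We deduce this from a multidimensional statement. For a polynomial map $P_i$, write $P_{i,j}$ for its homogeneous part of degree $j$.

\begin{definition}
Distinct polynomial maps $P_0=0,P_1,\dots,P_k\colon\Z^m\to\Z^r$, with integer coefficients and vanishing at $0$, are \emph{nondegenerate} if for each $j$ one of the following holds.
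\begin{itemize}
\item $P_{i,j}=0$ for all $i$;
\item for all $i\ne i'$, the values of $P_{i,j}-P_{i',j}$ span $\R^r$.
\end{itemize}
\end{definition}

\begin{theorem}\label{t:general}
Let $P_0,\dots,P_k$ be nondegenerate. There is $c>0$ such that, for $N$ sufficiently large, every $A\subseteq[N]^r$ of density at least $(\log N)^{-c}$ contains $k+1$ distinct points $x+P_0(y),\dots,x+P_k(y)$.
\end{theorem}

\begin{corollary}\label{c:similar}
For each of the following patterns there is $c>0$ such that every subset of $[N]^r$ avoiding it has density $O((\log N)^{-c})$.
\begin{itemize}
\item[(i)] The points $x+M_0y,\dots,x+M_ky$ with $y\ne0$, where the $M_i$ are integer $r\times r$ matrices with nonsingular pairwise differences.
\item[(ii)] A translated, rotated and dilated copy of a given finite subset of $\Z^r$, where $r\ge2$.
\end{itemize}
\end{corollary}

We do not obtain a bound for every progression. For instance, $x,x+y,x+2y,x+y^2$ is not balanced, and our method says nothing about it. For ordinary arithmetic progressions our bound is weaker than that of \cite{OAI}. We use no result from \cite{OAI}, and we use neither Szemer\'edi's theorem nor Theorem~\ref{t:BL}.

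\subsection{Discussion of the proof}
The argument has three parts.
\begin{itemize}
\item We give each homogeneous part $P_{i,j}$ its own coordinate. The lifted pattern is invariant under the dilation which multiplies the $j$th coordinate by $q^j$, and this removes the first obstacle. The estimates of Kravitz, Kuca and Leng \cite{KKL} control the lifted pattern only along the coordinate of top degree. We upgrade this to control by a full Gowers norm, with polynomial bounds. The removal of dual functions in this step is in the spirit of Frantzikinakis and Kuca \cite{FK}.

\item We choose a subgrid maximizing $(\text{density})\cdot(\log(\text{size}))^{\omega}$ for a small constant $\omega$. On it the normalized indicator function has, for each $R$, a model bounded by $R^{O(\omega)}$ and accurate to within $R^{-c}$ in Gowers norm. Telescoping over dyadic $R$ compares the count of patterns with the count for a constant function. No step loses a factor depending on $\alpha$, and this removes the second obstacle.

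\item To build these models we need an inverse theorem with polynomial correlation whose structured objects are exact partitions of unity. We prove one in Section~\ref{s:inverse}. Its strategy is to remove top-degree frequencies by means of \cite{Len,LSSa}, and to finish with the sifting of Kelley and Meka \cite{KM} and the almost-periodicity of Schoen and Sisask \cite{SS}. This strategy is that of the shift comparison theorem in \cite{OAI}. Here it must be carried out on a whole partition at once, which we do by viewing the partition as a communication protocol.
\end{itemize}

\subsection{Organization of the paper}
Section~\ref{s:not} fixes notation and records the results on nilsequences that we cite. In Section~\ref{s:ratner} we deduce a Ratner-type theorem from Leng's theorem. Section~\ref{s:protocol} treats protocols, and Section~\ref{s:inverse} proves the inverse theorem. Section~\ref{s:control} establishes Gowers norm control. The main results are proved in Section~\ref{s:main}.

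\section{Notation and conventions}\label{s:not}

\subsection{Asymptotic notation}
Implied constants may depend on the number of variables, on degrees, and on the pattern. The letter $p$ denotes a large integer and $\delta$ a number in $(0,1/2)$. We write $\cQ$ for a quantity of size at most $\exp(p^{O(1)})$ which may change at each occurrence.

A \emph{box} $\Omega\subseteq\Z^D$ is a product of intervals, of lengths $N_1,\dots,N_D$. A \emph{progression} is a product of arithmetic progressions. Whenever a box and a parameter $p$ appear together, we assume that all $N_i\ge\exp(p^C)$ for a sufficiently large constant $C$.

\subsection{Gowers norms}
Let $\Delta_hf(x)=f(x)\overline{f(x+h)}$. For $f$ supported on $\Omega$ we put
\[\|f\|_{U^s(\Omega)}^{2^s}=|\Omega|^{-s-1}\sum_{x,h_1,\dots,h_s\in\Z^D}\Delta_{h_1}\cdots\Delta_{h_s}f(x).\]
The letter $\G$ denotes a finite abelian group, on which norms and convolutions use the uniform probability measure. For finite multisets $H_1,\dots,H_s$ in $\G$, the \emph{box norm} is given by
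\[\|f\|_{H_1,\dots,H_s}^{2^s}=\E_{x\in\G}\E_{h_i,h_i'\in H_i}\Delta_{h_1-h_1'}\cdots\Delta_{h_s-h_s'}f(x).\]
When every $H_i$ is a subgroup $V$ we write $\|f\|_{U^s(V)}$. For real $f$ we have $\|f\|_{U^s(V)}^{2^s}=\E f\cdot\mathcal{D}f$, where
\[\mathcal{D}f(x)=\E_{h\in V^s}\prod_{e\in\{0,1\}^s\setminus\{0\}}f(x+e\cdot h)\]
is the \emph{dual function} of $f$ along $V$.

\subsection{Nilsequences}
We use the definitions in \cite[Section 2]{Len} of filtered nilmanifolds, complexity, polynomial, smooth and rational sequences, horizontal characters, and the norm $\|\cdot\|_{C^\infty(\Omega)}$. Subgroups other than lattices are connected. We write $G_i$ for the filtration and $G_{(i)}$ for the lower central series.

\begin{definition}
An \emph{orbit} of degree $s$ and size $p$ is a map $x\mapsto g(x)\Gamma$. Here $g\colon\Z^D\to G$ is a polynomial sequence, and $G/\Gamma$ has degree at most $s$, dimension at most $p$ and complexity at most $e^p$. A \emph{nilsequence} of size $p$ is a $1$-bounded, $e^p$-Lipschitz function of such an orbit. A \emph{test} is a nilsequence with values in $[0,1]$.
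\end{definition}

We use the estimates of \cite[Appendix B]{Len} freely. In particular, products of at most $p$ factors, $\cQ$-rational subgroups, and quotients by such subgroups have size $p^{O(1)}$. A $\cQ$-rational sequence is periodic modulo $\Gamma$, with period $\cQ$. If $V$ is a central $\cQ$-rational subgroup, then a $\cQ$-Lipschitz function is, up to a uniform error $1/\cQ$ of our choice, a sum of $\cQ$ functions which are $\cQ$-Lipschitz and have $V$-frequencies of size $\cQ$ \cite[Lemma A.6]{Len}.

Let $\mathfrak g_\Z$ be the integer span of the Mal'cev basis. By the Baker--Campbell--Hausdorff formula there is $M_0\le\cQ$ such that $\Gamma[M]=\exp(M\mathfrak g_\Z)$ is a subgroup of $\Gamma$ whenever $M_0\mid M$. We call $g(x)\Gamma[M]$ the \emph{cover of level $M$}. It has size $(p+\log M)^{O(1)}$.

\begin{theorem}[Leng--Sah--Sawhney]\label{t:LSS}
Let $f\colon\Omega\to\mathbb C$ be $1$-bounded.
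\begin{itemize}
\item[(i)] If $\|f\|_{U^{s+1}(\Omega)}\ge e^{-p}$, then $|\E_\Omega f\psi|\ge1/\cQ$ for a nilsequence $\psi$ of degree $s$ and size $p^{O(1)}$.
\item[(ii)] If $|\E_\Omega f\psi|\ge e^{-p}$ for a nilsequence $\psi$ of degree $s$ and size $p$, then $\|f\|_{U^{s+1}(\Omega)}\ge1/\cQ$.
\end{itemize}
\end{theorem}

For $D=1$ these are \cite[Theorem 1.2 and Lemma B.5]{LSSa}. Part (i) for general $D$ follows by mapping $\Omega$ linearly and Freiman isomorphically into an interval of length $O(|\Omega|)$. Part (ii) is the usual induction on the degree by van der Corput's inequality, and its inputs \cite[Lemmas A.3, A.4 and A.6]{Len} hold in any number of variables.

Call a horizontal character $\eta$ \emph{$K$-major} for $g$ on $\Omega$ if it has size at most $K$ and $\|\eta\circ g\|_{C^\infty(\Omega)}\le K$. The following combines \cite[Theorem 4 and Lemma A.1]{Len}.

\begin{theorem}[Leng]\label{t:Leng}
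Let $g(x)\Gamma$ be an orbit of size $p$, where $G$ has step $\ell$.
\begin{itemize}
\item[(i)] Let $F$ be $e^p$-Lipschitz, with a nonzero $G_{(\ell)}$-frequency $\xi$ of size at most $e^p$. If $|\E_\Omega F(g(x)\Gamma)|\ge e^{-p}$, then there are $\cQ$-major horizontal characters whose common kernel $G'$ satisfies $\xi(G'_{(\ell)})=0$.
\item[(ii)] Let $G'$ be the common kernel of a set of $e^p$-major horizontal characters. Then $g=\eps g'\gamma$ for polynomial sequences such that $\eps$ is $\cQ$-smooth on $\Omega$, $\gamma$ is $\cQ$-rational, and $g'$ takes values in $G'$.
\end{itemize}
\end{theorem}

\subsection{Decision trees}
\begin{definition}
A \emph{query} of size $p$ consists of an orbit $Z$ of size $p$ and a partition of unity $(\varphi_a)$ on its nilmanifold into at most $e^p$ nonnegative $e^p$-Lipschitz functions. On input $x$ it returns $a$ with probability $\varphi_a(Z(x))$.

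A \emph{decision tree} makes $O(1)$ queries in turn, each determined by the previous answers. We write $T_t(x)$ for the probability that it reaches the vertex $t$ on input $x$.
\end{definition}

The orbit may be trivial, in which case the query is a random choice independent of $x$.

\begin{definition}
A \emph{partition} of size $p$ is a family $\mathcal T$ of at most $e^p$ tests of size $p$ which sum to $1$. The \emph{bias} of $u$ on $\mathcal T$ is $\sum_{T\in\mathcal T}|\E_\Omega uT|$.
\end{definition}

The leaves of a decision tree of size $p$ form a partition of size $p^{O(1)}$.

\section{A Ratner-type factorization}\label{s:ratner}
Leng \cite[Example 1]{Len} observed that the factorization theorem of Green and Tao \cite{GT12} must lose a double exponential in the dimension. This loss disappears if equidistribution is tested only at the original scale, on the original nilmanifold.

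\begin{proposition}\label{p:ratner}
Let $g(x)\Gamma$ be an orbit of size $p$. There are a $\cQ$-rational subgroup $L$ and a factorization $g=\eps g'\gamma$, with $\eps$ $\cQ$-smooth on $\Omega$, $\gamma$ $\cQ$-rational and $g'$ taking values in $L$, such that
\[\Big|\E_{x\in\Omega'}\Big(F(g(x)\Gamma)-\int F(\eps(x)l\gamma(x)\Gamma)\,dl\Big)\Big|\le e^{-p}\]
for every $e^p$-Lipschitz $F$ and every progression $\Omega'\subseteq\Omega$ with $|\Omega'|\ge e^{-p}|\Omega|$. The integral is the Haar average over the closed orbit $L\gamma(x)\Gamma$.
\end{proposition}

\begin{proof}
We induct on the step $\ell$, the case of the trivial group being clear. Let $G'$ be the common kernel of all $\exp(p^C)$-major horizontal characters, with $C$ large. Factor $g=\eps_1g_1\gamma_1$ by Theorem~\ref{t:Leng}(ii). The group $K=G'_{(\ell)}$ is central in $G$ and $\cQ$-rational. Let $\bar F$ be the average of $F$ over $K$.

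We claim that $F$ and $\bar F$ have the same average along $g$ on $\Omega'$, up to $e^{-p}/2$. Up to a small uniform error, $F-\bar F$ is a sum of functions whose $G_{(\ell)}$-frequencies are nonzero on $K$, with bounds independent of $C$. If the claim fails, one of these functions has a large average. Let $\xi$ be its frequency. Theorem~\ref{t:Leng}(i) gives characters which are major on $\Omega'$ and whose common kernel $G''$ satisfies $\xi(G''_{(\ell)})=0$. By \cite[Lemma A.12]{Len}, nonzero multiples of them are $\exp(p^C)$-major on $\Omega$ if $C$ is large. Hence $G'\subseteq G''$ and $\xi(K)=0$, a contradiction.

Choose $M\le\cQ$ with $\Gamma[M]\subseteq\gamma_1(x)\Gamma\gamma_1(x)^{-1}$ for all $x$, and let $\Gamma'=G'\cap\Gamma[M]$. The group $G'/K$ has step less than $\ell$. Apply the inductive hypothesis to the orbit of $g_1$ on $G'/K\Gamma'$, with a large parameter $p'=p^{O(1)}$. Lift its smooth and rational factors to $G'$ by a rational linear section of the Lie algebra which respects the filtrations. This gives $g_1=\eps_2g'\gamma_2$, where $g'$ takes values in a $\cQ$-rational subgroup $L\supseteq K$. Put $\eps=\eps_1\eps_2$ and $\gamma=\gamma_2\gamma_1$.

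If $p'$ is large, we may split $\Omega'$ into progressions of size at least $e^{-p'}|\Omega|$ on which $\eps_1$ is as close as we need to a constant $\eps_0$, and $\gamma_1\Gamma$ equals a constant $\gamma_0\Gamma$. We may take $\eps_0,\gamma_0$ of size $\cQ$. The function $y\mapsto\bar F(\eps_0y\gamma_0\Gamma)$ is then well defined and $e^{p'}$-Lipschitz on $G'/K\Gamma'$. Applying the inductive conclusion to it and summing over the pieces proves the required estimate for $\bar F$, with error $e^{-p}/2$. Since $K\subseteq L$, the integrals of $F$ and $\bar F$ agree.
\end{proof}

We use this to recognize when a central coordinate is determined by the others.

\begin{lemma}\label{l:rigid}
In the setting of Proposition~\ref{p:ratner}, let $V$ be a central $\cQ$-rational subgroup with $L\cap V$ trivial, and let $\pi\colon G\to G/V$ be the quotient map. For every cover $g(x)\Gamma'$ of level $\cQ$, there are a cover $\pi g(x)\Gamma''$ of level $\cQ$ and a positive integer $q\le\cQ$ such that
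\[d(g(x)\Gamma',g(x')\Gamma')\le\cQ\Big(d(\pi g(x)\Gamma'',\pi g(x')\Gamma'')+\max_i\frac{|x_i-x_i'|}{N_i}\Big)\]
for all $x,x'\in\Omega$ with $x\equiv x'\pmod q$.
\end{lemma}

\begin{proof}
Choose a rational linear map $S\colon\log(G/V)\to\log G$ of height $\cQ$ which inverts $\pi$ on $\log L$. For $\gamma_0\in\gamma(\Z^D)\Gamma$ put $L_0=\gamma_0^{-1}L\gamma_0$. The map $\mathrm{Ad}(\gamma_0)^{-1}S\,\mathrm{Ad}(\pi\gamma_0)$ inverts $\pi$ on $\log L_0$. Its entries have a common denominator $\cQ$ independent of $\gamma_0$. We may therefore choose $\Gamma''$ so that, for every $\gamma_0$, the conditions $l\in L_0$ and $\pi(l)\in\Gamma''$ imply $l\in\Gamma'$.

Let $\Gamma^\circ\subseteq\Gamma'\cap\pi^{-1}(\Gamma'')$ define a cover of level $\cQ$, and let $q$ be a period of $\gamma(x)\Gamma^\circ$. If $x\equiv x'\pmod q$, then $\gamma(x)\Gamma^\circ=\gamma(x')\Gamma^\circ=\gamma_0\Gamma^\circ$ for some $\gamma_0$ of size $\cQ$. Thus
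\[g(x)\Gamma^\circ=\eps(x)\gamma_0l\Gamma^\circ,\qquad g(x')\Gamma^\circ=\eps(x')\gamma_0l'\Gamma^\circ,\qquad l,l'\in L_0.\]
Replacing $\eps(x')$ by $\eps(x)$ costs the second term in the claimed bound. Left translation by $\eps(x)\gamma_0$ distorts distances by a factor of at most $\cQ$. Finally, $\pi(l)\Gamma''\mapsto l\Gamma'$ is well defined and $\cQ$-Lipschitz on the subnilmanifold $\pi(L_0)\Gamma''/\Gamma''$. The intrinsic and ambient metrics on this subnilmanifold agree up to a factor $\cQ$ by \cite[Lemma B.9]{Len}.
\end{proof}

\section{Simulating protocols}\label{s:protocol}
In this section $\theta=1/p$ and $\kappa=e^{-p^2}$. We use Bohr sets
\[B=B(\Xi,\rho)=\{x\in\G:\|\xi(x)\|_{\R/\Z}\le\rho\text{ for all }\xi\in\Xi\}\]
of rank $|\Xi|\le p^{O(1)}$. We write $\beta(B)=|B|/|\G|$ and $\mu_B=1_B/\beta(B)$. Recall from \cite[Section 4.4]{TV} that $\beta(B)\ge\rho^{|\Xi|}$, and that some radius in $[\rho/2,\rho]$ is \emph{regular}. Regularity means that multiplying the radius by $1+t$, where $|t|\le1/(100|\Xi|)$, multiplies the size by $1+O(|t||\Xi|)$.

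A \emph{refinement} of $B$ of \emph{cost} $R$ is a regular Bohr set $B(\Xi',\rho')$ with $\Xi'\supseteq\Xi$, $|\Xi'\setminus\Xi|\le R$ and $e^{-R}\rho\le\rho'\le\rho$. Costs add under successive refinement, and a regular Bohr set is a refinement of itself. We need the following case of \cite[Theorem 5.4]{SS}.

\begin{theorem}[Schoen--Sisask]\label{t:SS}
Let $A,M,L\subseteq\G$ be nonempty, with $\eta=|M|/|L|\le1$. Let $B$ be a regular Bohr set of rank $d$ and radius $\rho$, with $|A+B|\le K|A|$. There is a regular sub-Bohr set $B'$ of $B$, of rank at most $d+d'$ and radius at least $\rho\theta\eta^{1/2}/(d^2d')$, where $d'\ll\theta^{-2}\log^2(2/\theta\eta)\log(2/\eta)\log(2K)$, such that
\[\|\mu_A*\mu_M*1_L(\cdot+t)-\mu_A*\mu_M*1_L\|_\infty\le\theta\quad\text{for all }t\in B'.\]
\end{theorem}

For each regular $B=B(\Xi,\rho)$ fix regular Bohr sets $B_1,B_2,B_3$ with the same frequencies, where $B_i$ has radius in $[\kappa^{i+1}\rho/2,\kappa^{i+1}\rho]$. Put
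\[\nu_B=\mu_{B_1}*\mu_{B_1}*\mu_{B_2}*\mu_{B_2}.\]
The next lemma is a version of the sifting argument of \cite{KM}, arranged as in \cite{BS}.

\begin{lemma}\label{l:KM}
There is $R_*=p^{O(1)}$ with the following property. Let $B$ be regular. Let $F,F'\colon\G\to[0,e^{O(p)}]$ satisfy $F*\mu_{B'}\le1$ and $F'*\mu_{B'}\le1$ for every refinement $B'$ of cost $R_*$. Then the set
\[E=\{x:\E_{y\in B}F(y)F'(x-y)>1+13\theta\}\]
satisfies $1_E*\nu_B\le\kappa$ everywhere.
\end{lemma}

\begin{proof}
By translating $F'$, it suffices to bound $\nu_B(E)$. We may restrict $F$ and $F'$ to $B$, since by regularity this changes the average by less than $\theta$ on the support of $\nu_B$. Let $n=2p^3$ and $c(t)=\E_{y\in B}F(y)F(y+t)$, and define $c'$ from $F'$ in the same way. Since $\widehat{\nu_B}\ge0$, Fourier expansion and Cauchy--Schwarz give
\[\E_{x\sim\nu_B}\big(\E_{y\in B}F(y)F'(x-y)\big)^n\le(\E_{\nu_B}c^n)^{1/2}(\E_{\nu_B}c'^n)^{1/2}.\]
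By Markov's inequality and symmetry, it is enough to show that $\E_{\nu_B}c^n\le(1+10\theta)^n$.

Suppose not. Then there is $a\in B_1+B_2$ with $\E_{t_1\in B_1,t_2\in B_2}c(a+t_1-t_2)^n>(1+10\theta)^n$. Let $L=\{t\in B_1+B_2:c(a+t)>1+5\theta\}$. Choose $y_1,\dots,y_n\in B$ independently and uniformly, and set
\[A_1(t)=\prod_iF(y_i+a+t),\qquad A_2(t)=\prod_iF(y_i+t).\]
By regularity, $\E_yA_1(t_1)A_2(t_2)$ is the $n$th power of a number within $\theta$ of $c(a+t_1-t_2)$. Hence
\[\E_y\E_{t_1,t_2}A_1(t_1)A_2(t_2)\big(\theta-1_{t_1-t_2\notin L}\big)\ge\theta(1+9\theta)^n-(1+6\theta)^n\ge1.\]
Fix a suitable $y$ and decompose $A_1,A_2$ into level sets. We obtain sets $X_i\subseteq B_i$ of relative density at least $e^{-O(pn)}$ such that $x_1-x_2\in L$ with probability at least $1-\theta$, for uniform $x_i\in X_i$. In particular $|X_1|\le2|L|$. By discarding at most half of $X_1$, starting with the worst elements, we may assume $|X_1|\le|L|$.

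We have $|L|\le2|B_1|$ and $|X_2+B_3|\le2|B_2|$. Apply Theorem~\ref{t:SS} to $X_2,-X_1,L$ and $B_3$. It gives a refinement $B'$ of $B$, of cost $p^{O(1)}$, such that
\[\E_{x_1,x_2}\E_{t\in B'}c(a+x_1-x_2+t)\ge(1+5\theta)(1-2\theta)>1.\]
But the left side is at most $\E_BF\cdot\|F*\mu_{B'}\|_\infty\le1$.
\end{proof}

Let $y,z\in\G$ be independent and uniform, and let $x=y+z$. Three players hold $x$, $y$ and $z$ respectively. In a \emph{protocol} they announce $O(1)$ messages in a fixed order. Each message lies in a set of size at most $e^p$. It is random, with a law depending on the speaker's input and on the transcript so far.

\begin{proposition}\label{p:simulate}
For every protocol there is a process with input $x$ alone which outputs a transcript or aborts, such that the joint law of $x$ and the transcript is correct up to $O(\theta)$ in total variation. The process has $O(1)$ steps, each of one of the following kinds.
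\begin{itemize}
\item A message of the first player, generated by her rule at some transcript.
\item A query of degree $1$ and size $p^{O(1)}$, to an orbit given by characters of $\G$.
\item A random choice among $\cQ$ outcomes, with probabilities depending only on the earlier outcomes.
\end{itemize}
\end{proposition}

\begin{proof}
By inserting empty messages, arrange the protocol into $\ell=O(1)$ rounds. In each round the first player speaks, followed by one of the other two, who alternate. The probability of a partial transcript $t$ given the inputs has the form $w_t(x)\sigma_t(y)\tau_t(z)$.

\textbf{Step 1: States.} After $i$ rounds, the process has either aborted or is in a \emph{state} $(t,B,\sigma,\tau,m,W)$. It reaches this state with probability $m\,w_t(x)W(x)$, where $m$ comes from its random choices and $W$ from its queries. Here $B$ is a regular Bohr set and $\sigma,\tau\colon\G\to[0,1]$. We regard $\sigma$ as a function of the input of whichever of the last two players speaks next, and $\tau$ as a function of the input of the other.

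Put $p_0=0$ and $p_{i+1}=2p_i+2p$, so that $p_i=O(p)$. Put $R_\ell=R_*$ and $R_i=p^3R_{i+1}$. We maintain the following properties.
\begin{itemize}
\item[(a)] The function $\sigma$ is supported on a translate of $B$, and $m\ge e^{-p_i}\beta(B)$.
\item[(b)] We have $\|\sigma\|_1\|\tau*\mu_{B'}\|_\infty\le(1+\theta)^im$ for every refinement $B'$ of $B$ of cost $R_i$.
\item[(c)] As functions of $(y,z)$, the products $w_tW\sigma\tau$ over the states with transcript $t$ sum to at most $w_t\sigma_t\tau_t$. Their total mass over all states is at least $1-2i\theta$.
\end{itemize}
Initially $B=\G$ and $\sigma=\tau=W=m=1$.

\textbf{Step 2: One round.} First generate the first player's message by her rule. The next message splits $\sigma$ as a sum of at most $e^p$ functions, namely $\sigma$ times the probability of each message. We decompose each of these further.

Call a function a \emph{spread piece} if it is supported on a translate $a+\tilde B$ of a refinement of $B$, it has mean $\alpha\ge e^{-p_i-2p}$ there, and its convolution with $\mu_{B'}$ is at most $(1+\theta)\alpha$ for every refinement $B'$ of $\tilde B$ of cost $R_{i+1}$. Any function of mean at least $e^{-p_i-2p}$ on a translate of $B$ has a restriction which is a spread piece. Indeed, we may pass to denser restrictions at most $O(p^2)$ times, so $\tilde B$ has cost $O(p^2R_{i+1})$. Remove spread pieces in this way for as long as possible. There are at most $\cQ$ of them, and the remainders have total $L^1$ norm at most $e^{-p_i-p}\beta(B)\le\theta m$.

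The process selects a piece $\tilde\sigma$ with probability $\|\tilde\sigma\|_1/\|\sigma\|_1$ and records the corresponding message. With the remaining probability it aborts. Let $\tilde B=B(\Xi,\rho)$ belong to the selected piece. The process next queries the orbit $(\xi(x))_{\xi\in\Xi}\in\T^\Xi$, using products of tent functions of mesh comparable to $\kappa\rho$ and support of diameter at most $\kappa\rho$. Let $\varphi(x)$ be the probability of the answer, and fix $x_0\in\G$ with $\varphi(x_0)>0$. The new state has Bohr set $\tilde B$ and
\[\sigma'=\tau1_{x_0-a+\tilde B},\qquad\tau'=\tilde\sigma,\qquad m'=m\frac{\|\tilde\sigma\|_1}{\|\sigma\|_1},\qquad W'=W\varphi.\]

Since $\|\sigma\|_1\le\beta(B)$, we have $m'\ge e^{-p_i}\alpha\beta(\tilde B)$, which gives (a). For (b), observe that
\[\|\sigma'\|_1\|\tau'*\mu_{B'}\|_\infty\le\beta(\tilde B)\|\tau*\mu_{\tilde B}\|_\infty(1+\theta)\alpha\le(1+\theta)^{i+1}m'.\]
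For (c), we have only split and discarded mass. At a given $x$, discarding the remainders lowers $\sigma*\tau(x)$ by at most $\theta m$. For $x$ in the support of $\varphi$, regularity shows that restricting $\tau$ lowers $\tilde\sigma*\tau(x)$ by at most $\kappa^{1/2}\beta(\tilde B)\le\theta m'$. As $\sum m\,w_tW\le1$ over the states of any one round, the mass lost is at most $2\theta$.

\textbf{Step 3: Finishing the proof.} Consider a state produced in the last round, with the notation above. Let $\lambda=(1+\theta)^{\ell-1}m/\|\sigma\|_1\ge e^{-O(p)}$. By (b) and the definition of a spread piece, Lemma~\ref{l:KM} applies on $\tilde B$ to $\tau'(a+\cdot)/((1+\theta)\alpha)$ and $\sigma'/\lambda$. Therefore
\begin{equation}\label{e:dominate}
\sigma'*\tau'\le(1+O(\theta))\lambda\alpha\beta(\tilde B)=(1+O(\theta))m'
\end{equation}
outside a set $E$ with $1_E*\nu_{\tilde B}\le\kappa$. On $E$ we still have $\sigma'*\tau'\le\beta(\tilde B)\le e^{O(p)}m'$.

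Replace each factor $\varphi$ of $W'$ by its supremum over shifts of size at most $4\kappa^2\rho$ in its torus, where $\rho$ is the radius used in that round. Call the resulting product $W^+$. In each round the enlarged functions sum to at most $(1+O(\kappa))^{|\Xi|}\le2$. Hence $\sum m'W^+\le2^\ell e^{\ell p}$ over all final states, the second factor counting the messages of the first player. Moreover $W'(x-v)\le W^+(x)$ for $v$ in the support of $\nu_{\tilde B}$, so
\[\E W'1_E\le\E W^+(1_E*\nu_{\tilde B})\le\kappa\E W^+.\]
It follows that the sets $E$ carry at most $e^{O(p)}\kappa\le\theta$ of the mass in (c).

After removing them we have a measure on pairs $(x,t)$ of mass $1-O(\theta)$. By (c) it is dominated by the true law. By \eqref{e:dominate} it is dominated by $1+O(\theta)$ times the simulated law. The two laws are therefore within $O(\theta)$ of each other.
\end{proof}

\section{An inverse theorem with decision trees}\label{s:inverse}

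\begin{theorem}\label{t:inverse}
Let $u\colon\Omega\to[-1,1]$ satisfy $\|u\|_{U^{s+1}(\Omega)}\ge\delta$, where all sides of $\Omega$ are at least $\exp(\delta^{-C})$ for a large constant $C$. Then there is a decision tree of degree $s$ and size $\delta^{-O(1)}$ on whose leaves $u$ has bias at least $\delta^{O(1)}$.
\end{theorem}

We argue by induction on $s$. The inductive hypothesis gives a tree for each of many derivatives $\Delta_hu$, and the task is to remove the dependence of its orbits on $h$. We begin with a replacement argument of the type used in \cite{PP}.

\begin{lemma}\label{l:list}
Let $i\ge1$, let $a,b\colon\Z^D\to\mathbb C$ be $1$-bounded, and let $H\subseteq\Omega-\Omega$. For each $h\in H$ let $\chi_h$ be a nilsequence of degree $i$ and size $p$ with $|\E_{x\in\Omega}a(x)b(x+h)\chi_h(x)|\ge e^{-p}$. Then there is a list of $\cQ$ nilsequences of degree $i+1$ and size $p^{O(1)}$ with the following property. For all but $e^{-p}|\Omega|$ elements $h\in H$, there are $\psi,\psi'$ in the list with
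\[|\E_{x\in\Omega}\psi(x)\psi'(x+h)\chi_h(x)|\ge1/\cQ.\]
\end{lemma}

\begin{proof}
By greedy removal, it suffices to find one pair serving $|\Omega|/\cQ$ shifts when $|H|\ge e^{-p}|\Omega|$. For suitable unimodular $c_h$, the bilinear form
\[S(a,b)=|\Omega|^{-1}\sum_{h\in H}c_h\E_{x\in\Omega}a(x)b(x+h)\chi_h(x)\]
is at least $e^{-2p}$. Write it as $\E_\Omega a\overline{a^*}$, where $a^*=O(1)$ does not depend on $a$. Cauchy--Schwarz gives $S(a^*,b)\ge e^{-4p}$. By Theorem~\ref{t:LSS}(ii), we have $\|a^*b(\cdot+h)\|_{U^{i+1}(\Omega)}\ge1/\cQ$ for $|\Omega|/\cQ$ shifts $h$. Summing over $h$ and using the Gowers--Cauchy--Schwarz inequality gives $\|a^*\|_{U^{i+2}(\Omega)}\ge1/\cQ$. Theorem~\ref{t:LSS}(i) now provides $\psi$ with $|S(\psi,b)|\ge1/\cQ$. The same argument in the second variable, on the box $\Omega+\Omega-\Omega$, provides $\psi'$ with $|S(\psi,\psi')|\ge1/\cQ$.
\end{proof}

The intermediate objects in the induction are as follows.

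\begin{definition}
A \emph{scheme} of size $p$ consists of a list $\mathcal Z$ of at most $e^p$ orbits of degree $s$, a set $H\subseteq\Omega-\Omega$, and the following data for each $h\in H$.
\begin{itemize}
\item A rooted tree of depth $O(1)$, with at most $e^p$ children per vertex, and a sign $\pi_t$ at each leaf $t$.
\item At each internal vertex $t$, a \emph{listed orbit} $Z_t\in\mathcal Z$ and an arbitrary \emph{free orbit} $Y_t$. All orbits have size $p$.
\item At each vertex $t$, a function $T_t\colon\Omega\to[0,1]$, equal to $1$ at the root. The functions at the children of $t$ are $e^p$-Lipschitz, $[0,1]$-valued functions of a single cover, of level at most $e^p$, of
\[x\mapsto\big(Z_v(x),Z_v(x+h),Y_v(x)\big)_v,\]
where $v$ runs over the path from the root to $t$.
\end{itemize}
The \emph{score} of $h$ is
\begin{equation}\label{e:score}
\sum_{t\text{ leaf}}\pi_t\E_{x\in\Omega}u(x)u(x+h)T_t(x)-\sum_{t\text{ internal}}\E_\Omega\Big|T_t-\sum_{t'\text{ child of }t}T_{t'}\Big|.
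\end{equation}
\end{definition}

\begin{lemma}\label{l:lower}
Let $1\le i\le s-1$. Suppose that in a scheme of size $p$ all free orbits have degree $i$, and those at depth greater than $n$ have degree $i-1$. Then there is a scheme of size $p^{O(1)}$ on the same trees in which, in addition, the free orbits at depth $n$ have degree $i-1$. It is obtained by deleting at most $e^{-p}|\Omega|$ shifts and lowering each remaining score by at most $e^{-p}$.
\end{lemma}

\begin{proof}
The vertices at depth $n$ have disjoint sets of descendants, so we may treat them separately. Fix $h$ and such a vertex $t$. Let $V$ be the $i$th filtration group of $Y_t$, which is central.

\textbf{Step 1: Removing inactive frequencies.} The score is a sum of $e^{O(p)}$ terms of the form $\E_{x\in\Omega}a(x)b(x+h)F$. Here $(a,b)$ is $(u,u)$ or $(1,1)$, and $F$ is a $\cQ$-Lipschitz function of a cover of the orbits along one path. In each term involving $Y_t$, expand $F$ into $V$-frequencies with uniform error at most $e^{-p^2}$. Call a frequency $\xi\colon V\to\R$ \emph{active} if some component with that frequency contributes at least $1/\cQ$ in absolute value. Choose this threshold so that the inactive components contribute at most $e^{-p^2}$ in total.

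Let $V_0$ be the common kernel of the active frequencies. It is $\cQ$-rational. Replace the function at each strict descendant of $t$ by its average over $V_0$. Averaging an integrand over $V_0$ deletes only inactive components, so it changes the corresponding term by $O(e^{-p^2})$. This handles the first sum in \eqref{e:score}. In the second sum, each new integrand is at most the $V_0$-average of the old one, by the triangle inequality. Summing over $t$, we find that the score falls by at most $e^{-p}$.

We may now replace $Y_t$ and $V$ by their quotients by $V_0$. Then some active frequencies $\xi_1,\dots,\xi_m$, with $m\le p$, form a basis of the dual of $V$.

\textbf{Step 2: Explaining the active frequencies.} Take a component which shows that $\xi_j$ is active. Freeze its listed coordinates at $x$ and at $x+h$ by fine partitions of unity, and pigeonhole. We obtain
\[|\E_{x\in\Omega}a'(x)b'(x+h)\chi_j(x)|\ge1/\cQ.\]
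Here $a',b'$ belong to a list of $\cQ$ bounded functions which does not depend on $h$. The nilsequence $\chi_j$ has degree $i$ and $V$-frequency $\xi_j$, and it involves only free orbits along a path through $t$.

Each $h$ produces at most $\cQ$ such correlations, which we number. Apply Lemma~\ref{l:list}, with a larger parameter $p^{O(1)}$, to each number and each pair $(a',b')$. After deleting at most $e^{-p}|\Omega|$ shifts, we have
\begin{equation}\label{e:witness}
|\E_{x\in\Omega}\psi_j(x)\psi_j'(x+h)\chi_j(x)|\ge1/\cQ\qquad(1\le j\le m).
\end{equation}
The $\psi_j,\psi_j'$ have degree $i+1\le s$ and come from a list of length $\cQ$ independent of $h$.

Adjoin to $Z_t$ the orbits underlying all the $\psi_j$ and $\psi_j'$. Adjoin also the orbit $x\mapsto(x_l,x_l/2N_l)_{l\le D}\in\T^{2D}$, whose cover of any level divisible by $q$ records $x\bmod q$. There are only $\cQ$ possibilities for the new $Z_t$. Let $Y_t'$ be the product of the quotient of $Y_t$ by $V$ with the free orbits below $t$ which occur in the $\chi_j$. It has degree $i-1$.

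\textbf{Step 3: Eliminating $V$.} Consider the joint orbit formed by $Z_t(x)$, $Z_t(x+h)$, the free orbits from the root to $t$, and the free orbits below $t$ which occur in the $\chi_j$. Apply Proposition~\ref{p:ratner} to a cover on which all the products in \eqref{e:witness} are defined. Take its parameter so large that it applies to these products with an error smaller than the right side of \eqref{e:witness}.

If $L\cap V$ were nontrivial, some $\xi_j$ would be nonzero on it. The integral of the $j$th product over every translated $L$-orbit would then vanish, contradicting \eqref{e:witness}. So Lemma~\ref{l:rigid} applies. It shows that, on $\Omega$, each cover of $Y_t$ of level $\cQ$ is a $\cQ$-Lipschitz function of a cover of level $\cQ$ of
\[\big(Z_t(x),\ Z_t(x+h),\ (Y_v(x))_{v\text{ above }t},\ Y_t'(x)\big).\]
A $[0,1]$-valued Lipschitz function on a subset of a metric space extends to the whole space with the same constant. Hence every function below $t$ can be represented with $Y_t'$ in place of $Y_t$, with one cover for each set of siblings. This does not change its values on $\Omega$, so the score is unaffected.
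\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:inverse}]
For $s=0$ the trivial tree works. Let $s\ge1$. For $\delta^{O(1)}|\Omega|$ shifts $h$ we have $\|\Delta_hu\|_{U^s(\Omega)}\ge\delta^{O(1)}$. The inductive hypothesis gives a scheme with trivial listed orbits, free orbits of degree $s-1$, and all scores at least $\delta^{O(1)}$. Regard it as having size $p=\delta^{-C'}$, with $C'$ large.

Apply Lemma~\ref{l:lower} for $i=s-1,\dots,1$, and for each $i$ from the deepest level up to the root. After these $O(1)$ steps all free orbits are trivial. We still have $|H|\ge\delta^{O(1)}|\Omega|$ and scores at least $\delta^{O(1)}$, and the size is $\delta^{-O(1)}$.

Let $\G=\prod_l\Z/3N_l\Z$, and let three players hold $x$, $y=x+h$ and $z=-h$. When $h\in H$ they descend the tree of $h$ as follows.
\begin{itemize}
\item At the vertex $t$, the third player announces the listed orbits along the path, and the level of the cover.
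\item The first two players query this cover at $x$ and at $y$, using a fine partition of unity.
\item From the answers the third player knows each $T_{t'}(x)$, for $t'$ a child of $t$, to within any desired accuracy $1/\cQ$. She announces a child with probability proportional to these approximate values, or an arbitrary child if they all vanish.
\end{itemize}
At a leaf $t$, the second player announces a random sign with mean $u(y)$ and the third announces $\pi_t$. If $h\notin H$, her last message is $0$.

Let $\tilde T_t(x)$ be the probability of reaching $t$, and let $k_{t'}(x)$ be the probability of passing from $t$ to its child $t'$. Up to a negligible error,
\[\sum_{t'}|T_tk_{t'}-T_{t'}|\le\Big|T_t-\sum_{t'}T_{t'}\Big|.\]
By induction on the depth, $\sum_{t\text{ leaf}}\E_\Omega|\tilde T_t-T_t|$ is at most the second sum in \eqref{e:score}, again up to a negligible error. Consequently, if $\pi$ denotes the product of the last two messages, then $\E u(x)\pi\ge\delta^{O(1)}$.

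Apply Proposition~\ref{p:simulate} with a sufficiently large $p=\delta^{-O(1)}$. The first player's messages are queries of degree $s$, so the resulting process is a decision tree of degree $s$ and size $\delta^{-O(1)}$. Setting $\pi=0$ when it aborts, we still have $\E u(x)\pi\ge\delta^{O(1)}$. Since $\pi$ depends only on the leaf, this is the required bias.
\end{proof}

\section{Gowers norm control}\label{s:control}
Fix nondegenerate $P_0,\dots,P_k$ with $k\ge1$. Let $J$ be the set of $j$ for which the $P_{i,j}$ are not all zero. Put $D=r|J|$ and
\[\Omega(N)=\prod_{j\in J}[N^j]^r\subseteq\Z^D,\qquad\bP_i(y)=(P_{i,j}(y))_{j\in J}.\]
For real functions supported on $\Omega(N)$, define
\[\Lambda(f_0,\dots,f_k)=\E_{x\in\Omega(N)}\E_{y\in[N]^m}\prod_{i=0}^kf_i(x+\bP_i(y)).\]

\begin{proposition}\label{p:control}
There are $s,C=O(1)$ such that, if the $f_i$ are $1$-bounded, $|\Lambda(f_0,\dots,f_k)|\ge\delta$ and $N\ge\delta^{-C}$, then $\|f_i\|_{U^{s+1}(\Omega(N))}\ge\delta^{O(1)}$ for every $i$.
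\end{proposition}

We use two results of Kravitz, Kuca and Leng \cite[Theorem 1.1 and Corollary 6.2]{KKL}, stated for finite abelian groups. The constants do not depend on the group.

\begin{theorem}[Kravitz--Kuca--Leng]\label{t:KKL}
Let $f,f_0,\dots,f_k\colon\G\to\mathbb C$ be $1$-bounded.
\begin{itemize}
\item[(i)] Let $R_1,\dots,R_k$ be polynomials of degree at most $j$ with coefficients in $\G$, and let $\beta_i$ be the coefficient of $n^j$ in $R_i(n)$. Suppose that $K\ge\delta^{-C}$ and
\[\Big|\E_{x\in\G}\E_{n\in[K]}f_0(x)\prod_{i=1}^kf_i(x+R_i(n))\Big|\ge\delta.\]
Then the box norm of $f_0$ along the multisets $\beta_i\cdot[-K^j,K^j]$, each repeated $O(1)$ times, is at least $\delta^{O(1)}$.
\item[(ii)] Let $I$ be finite, let $\ell$ be a power of $2$, and suppose that $\E_{\iota\in I}\|f\|^{2^s}_{H_{1,\iota},\dots,H_{s,\iota}}\ge\delta$. There is $t=O_{s,\ell}(1)$ such that, on average over $\iota_1,\dots,\iota_t\in I$, the box norm of $f$ along all the sums
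\[H_{i,\iota_{n_1}}+\dots+H_{i,\iota_{n_\ell}}\qquad(i\le s,\ n_1<\dots<n_\ell\le t)\]
is at least $\delta^{O_{s,\ell}(1)}$.
\end{itemize}
\end{theorem}

Part (i) is stated in \cite{KKL} for lattices. To obtain the form above, absorb the constant terms into the $f_i$, and pull back along the translates of the homomorphism $\Z^{kj}\to\G$ which sends the basis vectors to the coefficients of the $R_i$. Then apply the lattice statement on a large cube, average over the translates, and let the cube grow.

We also need a standard weighted form of PET induction, as in \cite[Lemma 3.5]{FHK}.

\begin{lemma}\label{l:weighted}
Let $R_1,\dots,R_k$ be polynomials of degree at most $d$ with coefficients in $\G$, and let $F_i\colon\G\to\mathbb C$ be $1$-bounded. There is $s=O_{k,d}(1)$ such that, for every $A\colon[K]\to\mathbb C$,
\[\Big|\E_{n\in[K]}A(n)\E_{x\in\G}\prod_iF_i(x+R_i(n))\Big|\ll\|A\|_{U^s([K])}.\]
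\end{lemma}

\begin{proof}
The claim is trivial if all $R_i$ are constant. Otherwise apply Cauchy--Schwarz in $x$ to remove the factors with constant $R_i$. The square of the left side is then at most $K^{-1}$ times a sum over $h$ of expressions of the same kind. These have weight $\Delta_hA$ and polynomials $R_i(n),R_i(n+h)$, for the nonconstant $R_i$. Shift $x$ to subtract one of these polynomials of least degree $d'$.

For each degree, count the distinct leading coefficients. This count is unchanged in degrees above $d'$ and falls by one in degree $d'$, while the number of polynomials at most doubles. So the procedure ends after $O_{k,d}(1)$ steps. The lemma follows from the recursive formula for the Gowers norms and their monotonicity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:control}]
Embed $\Omega(N)$ in $\G=\prod_{j\in J}(\Z/C_0N^j\Z)^r$, where the constant $C_0$ is large enough to prevent wrap-around. From now on let $x$ range over $\G$ in the definition of $\Lambda$, and allow arbitrary $f_i\colon\G\to[-1,1]$. Let $V_j$ be the subgroup formed by the factors of index at least $j$.

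We show by downward induction on $j$ that $|\Lambda|\ge\delta$ implies $\|f_i\|_{U^{s_j}(V_j)}\ge\delta^{O(1)}$ for every $i$, with $s_j=O(1)$. This is trivial when $V_j=0$, and the case $j=\min J$ is the proposition. For the inductive step we may assume $j\in J$. By shifting $x$, it suffices to treat $f_0$. Write $V=V_{j+1}$ and $x=(z,v)$ with $v\in V$.

\textbf{Step 1: Passing to dual functions.} Write $\Lambda=\E f_1F$, where $F$ is $1$-bounded and does not depend on $f_1$. By Cauchy--Schwarz, $\Lambda(f_0,F,f_2,\dots,f_k)=\E F^2\ge\delta^2$. By induction, $\E F\cdot\mathcal DF\ge\delta^{O(1)}$, where $\mathcal D$ is the dual function along $V$. We may therefore replace $f_1$ by $\mathcal DF$. Repeating this, we may assume that $f_1,\dots,f_k$ are dual functions along $V$, and that $\Lambda\ge\delta_1=\delta^{O(1)}$.

\textbf{Step 2: Restricting to lines.} Let $\phi\colon\Z^{\rho}\to V$ be the homomorphism which builds each coordinate of index $l$ from $l$ digits in base $N$. Thus $\rho=O(1)$. The map $\phi$ sends the uniform measure on any box with sides at least $N$ to a measure of density $O(1)$ on $V$.

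Let $M=\delta^{-O(1)}$ be a parameter to be chosen at the end, and let $K=\lfloor c\delta_1N/M\rfloor$ with $c$ small. Fix any $a\in[M]^\rho$ and $b\in[M]^m$. Replace $y$ by $y+nb$, average over $n\in[K]$, and fix a suitable $y$. Then replace $v$ by $v+\phi(a)n^j$. We obtain
\begin{equation}\label{e:line}
\E_{z,v}\E_{n\in[K]}f_0(z,v+\phi(a)n^j)\prod_{i=1}^kf_i(z+R_i(n),v+R_i'(n))\ge\delta_1/2.
\end{equation}
Here $R_i'$ has bounded degree, $R_i$ has degree at most $j$, and the coefficient of $n^j$ in $R_i$ is $P_{i,j}(b)$, lying in the factor of index $j$.

\textbf{Step 3: Removing the shifts $R_i'$.} Fix $i\ge1$ and replace $z$ by $z-R_i(n)$. Let $A_{z,v}(n)$ be the product of all factors in \eqref{e:line} other than $f_i$. We have
\[f_i(z,v+R_i'(n))=\E_{h\in V^{s_{j+1}}}\prod_{e\ne0}F(z,v+R_i'(n)+e\cdot h).\]
In each factor, the shift $R_i'(n)$ can be absorbed into a coordinate $h_l$ with $e_l=1$. So Lemma~\ref{l:weighted} applies in the group $V^{s_{j+1}}$. It shows that $\|A_{z,v}\|_{U^{s'}([K])}\ge\delta^{O(1)}$ on average, for some $s'=O(1)$. We may thus replace $f_i(z,v+R_i'(n))$ by the dual function of $A_{z,v}$ on $\Z/2K\Z$, evaluated at $n$.

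Doing this for $i=1,\dots,k$ in turn gives $1$-bounded functions $A_i$ with
\[\E_{z,v}\E_{h^{(1)},\dots,h^{(k)}}\E_{n\in[K]}f_0(z,v+\phi(a)n^j)\prod_{i=1}^k\prod_{e\ne0}A_i(z+R_i(n),v,n+e\cdot h^{(i)})\ge\delta^{O(1)},\]
where $h^{(i)}\in(\Z/2K\Z)^{s'}$. In each factor, absorb $n$ into a coordinate of $h^{(i)}$, and then shift $v$ back by $\phi(a)n^j$. The result is an average as in Theorem~\ref{t:KKL}(i), of degree at most $j$, on $\G\times(\Z/2K\Z)^{ks'}$. As $f_0$ does not depend on the new coordinates, its box norm along the multisets
\[H_{i,(a,b)}=(P_{i,j}(b),-\phi(a))\cdot[-K^j,K^j]\subseteq V_j,\]
each repeated $O(1)$ times, is at least $\delta^{O(1)}$. This holds for every $(a,b)$, and the bound does not depend on $M$.

\textbf{Step 4: Concatenation.} Apply Theorem~\ref{t:KKL}(ii) with $\iota=(a,b)$ and $\ell\ge r+\rho$. By nondegeneracy, the vectors $(P_{i,j}(b),-a)$ span $\R^{r+\rho}$. The determinant of $r+\rho$ such vectors is therefore a nonzero polynomial in their parameters. It vanishes with probability $O(1/M)$. If $M$ is a sufficiently large power of $1/\delta$, we may fix $\iota_1,\dots,\iota_t$ such that none of these determinants vanishes and the concatenated box norm is at least $\delta^{O(1)}$.

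The combinations of $r+\rho$ independent vectors $(P_{i,j}(b),-a)$ with coefficients in $[-K^j,K^j]$ are distinct, and they lie in a cube of side $O(N^j)$. Each sum in the concatenated norm therefore has density at most $(N/K)^{O(1)}=\delta^{-O(1)}$ with respect to the uniform measure on $V_j$. The defining power of a box norm of order at least $2$ is an average over $h_1,h_1'$ of a nonnegative quantity. So we may replace these sums by $V_j$ one at a time, losing $\delta^{O(1)}$ each time. This completes the induction.
\end{proof}

\section{Proof of the main theorems}\label{s:main}
We keep the notation of Section~\ref{s:control}. For $u=(u_j)_{j\in J}$ and an integer $q\ge1$, put $q\star u=(q^ju_j)_{j\in J}$. A \emph{grid of size $H$} is a set $x+q\star\Omega(H)$, which we identify with $\Omega(H)$. A grid inside a grid is again a grid. Moreover
\begin{equation}\label{e:dilate}
q\star\bP_i(y)=\bP_i(qy),
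\end{equation}
so a copy of the lifted pattern in the coordinates of a grid is also a copy in the original coordinates.

\subsection{Freezing an orbit}
The following lemma adapts the partition argument of \cite[Section 2]{LSSb} to grids.

\begin{lemma}\label{l:freeze}
Let $Z$ be an orbit of size $p$, and let $N\ge\exp(p^C)$. There is $\sigma\ge p^{-O(1)}$ such that all but a proportion $N^{-\sigma}$ of $\Omega(N)$ can be partitioned into grids of size at least $N^\sigma$, on each of which $Z$ has diameter at most $N^{-\sigma}$.
\end{lemma}

\begin{proof}
We use Schmidt's theorem in the form given in \cite[Section 2]{LSSb} (see also \cite[Appendix A]{GT09}): for $\alpha_1,\dots,\alpha_n\in\R$ and $l\ge1$,
\[\min_{1\le q\le X}\max_i\|\alpha_iq^l\|_{\R/\Z}\ll_lnX^{-c_l/n^2}.\]
Apply this successively for $l=1,\dots,O(1)$, with decreasing ranges, and multiply the resulting integers. If $n\le p^{O(1)}$, this gives $q\le N^{1/2}$ with $\|\alpha_iq^l\|_{\R/\Z}\le N^{-p^{-O(1)}}$ for all these $i$ and $l$. Note also that translates of $q\star\Omega(H)$ tile all but a proportion $O(qH/N)$ of $\Omega(N)$.

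First consider $p^{O(1)}$ real polynomials of bounded degree on $\Z^D$. Choose $q$ as above for their top-degree coefficients, and take $H=N^{p^{-O(1)}}$ small enough. On every translate of $q\star\Omega(H)$, each polynomial is then the sum of an integer polynomial, a polynomial bounded by $O(1)$, and a polynomial of lower degree. After $O(1)$ repetitions we have grids on which only the first two kinds of summand remain.

Now write $Z(x)=g(x)\Gamma$ and induct on the step of $G$. Apply the last paragraph to the polynomials $\eta\circ g$, where $\eta$ runs over a maximal independent set of horizontal characters of size $\cQ$. On each resulting grid these characters are $\cQ$-major. So Theorem~\ref{t:Leng}(ii) gives $g=\eps g'\gamma$ there, with $g'$ taking values in $[G,G]$.

If this grid has size $H$, tile it by grids of size $\lfloor H^{1/2}\rfloor$ whose parameter $q$ is a period of $\gamma\Gamma$. On each of these, $\eps$ is within $\cQ H^{-1/2}$ of a constant $\eps_0$, and $\gamma\Gamma=\gamma_0\Gamma$, with $\eps_0,\gamma_0$ of size $\cQ$. Thus $Z$ is within $\cQ H^{-1/2}$ of $\eps_0\gamma_0(\gamma_0^{-1}g'\gamma_0)\Gamma$. The inductive hypothesis, applied to $\gamma_0^{-1}g'\gamma_0$ in $[G,G]$, completes the proof.
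\end{proof}

\subsection{The extremal grid}
We write $\Lambda(f)=\Lambda(f,\dots,f)$.

\begin{proposition}\label{p:grid}
There are $c,\lambda>0$ with the following property. Let $N$ be large, and let $A\subseteq\Omega(N)$ have density $\alpha_0\ge(\log N)^{-c}$. Then there is a grid of size at least $\exp(\sqrt{\log N})$ on which $A$ has density $\alpha\ge\alpha_0$, and in whose coordinates $\Lambda(1_A)\ge\lambda\alpha^{k+1}$.
\end{proposition}

\begin{proof}
Let $s$ be as in Proposition~\ref{p:control}. All tests below have degree $s$. Let $\omega>0$ be a small constant, to be chosen last, and put $c=\omega/2$. The constants $c_i,C_i$ and the implied constants do not depend on $\omega$.

\textbf{Step 1: Choosing the grid.} Among all grids in $\Omega(N)$ of size $H\ge2$, choose one maximizing $\alpha(\log H)^\omega$, where $\alpha$ is the density of $A$ on the grid. Comparison with $\Omega(N)$ gives $\log H\ge\sqrt{\log N}$ and $\alpha\ge\alpha_0\ge(\log H)^{-\omega}$.

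Pass to the coordinates of this grid, and rename $H$ as $N$. Put $\Omega=\Omega(N)$, $f=1_A/\alpha$ and $\kappa=\exp(-\sqrt{\log N})$. Then $\E_\Omega f=1$ and $0\le f\le(\log N)^\omega$. By maximality, $f$ has mean at most $\sigma^{-\omega}$ on every grid of size at least $N^\sigma\ge2$. Lemma~\ref{l:freeze} now gives
\begin{equation}\label{e:spread}
\E_\Omega fT\le p^{C_1\omega}\E_\Omega T+\kappa
\end{equation}
for every test $T$ of size $p\le(\log N)^{c_1}$.

\textbf{Step 2: A model at every scale.} Let $R$ be at least a large constant and at most $(\log N)^{c_2}$, with $c_2$ small. We claim that there is a function $g_R$ on $\Omega$ such that
\begin{equation}\label{e:model}
0\le g_R\le R^{C_2\omega}+\kappa^{1/2},\qquad\E_\Omega g_R\ge1-1/R,
\end{equation}
and such that $f-g_R$ has bias at most $2/R$ on every partition of size $R$.

For a partition $\mathcal T$, ignoring tests which vanish on $\Omega$, define
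\[f_T=\frac{\E_\Omega fT}{\E_\Omega T},\qquad g_{\mathcal T}=\sum_{T\in\mathcal T}f_TT,\qquad\mathcal E(\mathcal T)=\sum_{T\in\mathcal T}f_T^2\E_\Omega T.\]
If $\mathcal T'$ is another partition, the products $TT'$ form a partition $\mathcal T\vee\mathcal T'$. By Cauchy--Schwarz,
\[\sum_{T'}|\E_\Omega(f-g_{\mathcal T})T'|\le\sum_{T,T'}|f_{TT'}-f_T|\E_\Omega TT'\le\big(\mathcal E(\mathcal T\vee\mathcal T')-\mathcal E(\mathcal T)\big)^{1/2}.\]
Start from the trivial partition. As long as $f-g_{\mathcal T}$ has bias greater than $1/R$ on some partition of size $R$, adjoin that partition. Each step raises $\mathcal E$ by at least $R^{-2}$.

During the first $R^3$ steps, $\mathcal T$ has size $R^{O(1)}$. So \eqref{e:spread} gives $f_T\le R^{C_2\omega}+\kappa^{1/2}$ unless $\E_\Omega T<\kappa^{1/2}$. The tests of the latter kind contribute at most
\[(\log N)^{2\omega}\exp(R^{O(1)})\kappa^{1/2}\le1/R\]
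to each of $\mathcal E(\mathcal T)$ and $\E_\Omega g_{\mathcal T}$, if $c_2$ is small. Since $\sum_Tf_T\E_\Omega T=1$, we have $\mathcal E(\mathcal T)\le R^{C_2\omega}+2<R$ for small $\omega$. The process therefore stops within $R^3$ steps. Deleting the tests with $\E_\Omega T<\kappa^{1/2}$ from the final $g_{\mathcal T}$ gives $g_R$.

\textbf{Step 3: Telescoping.} The difference $g_R-g_{2R}$ has bias at most $3/R$ on every partition of size $R$. The same is true after dividing it by a number $O(R^{C_2\omega})$, at least $1$, which bounds both functions. By Theorem~\ref{t:inverse}, the normalized difference has $U^{s+1}$ norm $O(R^{-c_3})$. Proposition~\ref{p:control} and multilinearity give
\[|\Lambda(g_R)-\Lambda(g_{2R})|\ll R^{(k+1)C_2\omega-2c_4}\le R^{-c_4}\]
if $\omega$ is small.

Let $R_1$ be the largest power of $2$ not exceeding $(\log N)^{c_2}$. Since $f\le(2R_1)^{\omega/c_2}$, the same argument gives $|\Lambda(f)-\Lambda(g_{R_1})|\ll R_1^{-c_4}$ if $\omega$ is small. Summing over powers of $2$, starting from a large constant $R_0$, we obtain
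\[|\Lambda(f)-\Lambda(g_{R_0})|\ll R_0^{-c_4}.\]
By \eqref{e:model} we have $\E_\Omega|g_{R_0}-1|\le2(R_0^{C_2\omega}-1)+2/R_0$. Provided that $R_0^{C_2\omega}\le2$, it follows that
\[|\Lambda(f)-\Lambda(1_\Omega)|\ll R_0^{-c_4}+(R_0^{C_2\omega}-1).\]
Considering $y$ of size at most a small multiple of $N$ shows that $\Lambda(1_\Omega)\ge2\lambda$ for a constant $\lambda>0$. Choose first $R_0$ large and then $\omega$ small, so that the last error is at most $\lambda$. Then $\Lambda(f)\ge\lambda$.
\end{proof}

\subsection{Deducing Theorems~\ref{t:main} and~\ref{t:general}}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Let $A\subseteq[N]^r$ have density $\alpha_0\ge(\log N)^{-c/2}$, where $c$ comes from Proposition~\ref{p:grid}. Put $N'=\lfloor N^{1/(2\max J)}\rfloor$. By averaging over $x_0\in[N]^r$, we find that some set
\[A'=\Big\{u\in\Omega(N'):x_0+\sum_{j\in J}u_j\in A\Big\}\]
has density at least $\alpha_0-O(N^{-1/2})\ge(\log N')^{-c}$.

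Proposition~\ref{p:grid} gives a grid $u_0+q\star\Omega(H)$ on which $\Lambda(1_{A'})\ge(\log H)^{-O(1)}$. The values of $y$ with $P_i(qy)=P_{i'}(qy)$ for some $i\ne i'$ contribute only $O(1/H)$. By \eqref{e:dilate}, there are therefore $u$ and $y$ such that $u+\bP_i(qy)\in A'$ for all $i$ and the $P_i(qy)$ are distinct. As $P_i=\sum_{j\in J}P_{i,j}$, the points $x_0+\sum_ju_j+P_i(qy)$ lie in $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let the differences $P_i-P_{i'}$ have degree $d$ and vanish to order $d_0$ at $0$. Substitute
\[y=t_1+t_2^2+\dots+t_d^d.\]
Different powers of $y$ have no monomials in common. The power $y^l$ has a nonzero homogeneous part of degree $j$ exactly when $l\le j\le ld$. Each difference contains both $y^{d_0}$ and $y^d$, and the intervals $[d_0,d_0d]$ and $[d,d^2]$ cover $[d_0,d^2]$. So each difference has a nonzero part of degree $j$ exactly when $d_0\le j\le d^2$.

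The resulting polynomials in $t_1,\dots,t_d$ are thus nondegenerate, with $r=1$, and Theorem~\ref{t:general} applies. The points it provides are distinct, so $y\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:similar}]
For (i), apply Theorem~\ref{t:general} to $P_i(y)=(M_i-M_0)y$.

For (ii), let $v_0=0,v_1,\dots,v_k\in\Z^r$ be a translated mirror image of the given set. For $y\in\Z^r$ put
\[P_i(y)=|y|^2v_i-2(y\cdot v_i)y.\]
For $y\ne0$, this is $|y|^2$ times the reflection of $v_i$ in $y^\perp$. So the points $x+P_i(y)$ form a translated, rotated and dilated copy of the given set. As $y$ ranges over $\R^r\setminus\{0\}$, the reflections of $v_i-v_{i'}$ cover a sphere centered at the origin. Hence the values of $P_i-P_{i'}$ span $\R^r$, and Theorem~\ref{t:general} applies.
\end{proof}

\end{document}
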